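\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\K{\mathcal{K}}
\def\C{\mathcal{C}}
\def\S{\mathcal{S}}
\def\ind{\operatorname{ind}}
\def\div{\operatorname{div}}
\def\dist{\operatorname{dist}}

\title[The degree of mean field equations with variable coefficients]{The degree of mean field equations with variable coefficients on compact surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the mean field equation of a general second order elliptic operator on a compact surface, with conical singularities and with or without boundary, we prove compactness and compute the Leray--Schauder degree at every non-resonant parameter. The degree is generated by a product over the stagnation points of the drift, and for the Laplacian it is the formula of Chen and Lin. We also show that any number of bubbles can accumulate at a saddle point.
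\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a compact connected surface, possibly with boundary, with area element $dV$. Up to sign, a smooth second order elliptic operator on $\Sigma$ that annihilates constants has the form $aL$, where
$$
Lu=-\Delta_g u-\langle Y,\nabla u\rangle ,
$$
$g$ is a metric with area element $dV$, $a$ is a positive function and $Y$ is a vector field, the \emph{drift}. The operator $-\div(a\nabla u)$ is the case $Y=\nabla\log a$.

Fix a finite set $Q=\{q_1,\dots,q_n\}$ of interior points and numbers $\alpha_j>-1$. A positive function $h\in C^1(\Sigma\setminus Q)$ is \emph{admissible} if, in an isothermal coordinate $z$ centered at $q_j$, we have $h=|z|^{2\alpha_j}h_j$, where $h_j$ is continuous and positive and $|z||\nabla h_j|\to0$ as $z\to0$. Conical singularities and Dirac sources lead to such weights. The mean field equation of $aL$ is
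\begin{equation}\label{mf}
aLu=\rho\,\frac{ahe^{u}}{\int_\Sigma ahe^{u}\,dV}-\kappa,\qquad \rho>0 .
\end{equation}
If $\partial\Sigma\neq\emptyset$, we take $\kappa=0$ and $u=0$ on $\partial\Sigma$. If $\Sigma$ is closed, we take $\int_\Sigma u\,dV=0$, and $\kappa$ is an unknown constant; it equals $\rho/|\Sigma|$ for operators in divergence form. With the same side conditions we consider the Gelfand problem
\begin{equation}\label{gel}
Lw=\lambda he^{w}-\kappa/a,\qquad \lambda>0,
\end{equation}
and we write $\sigma=\lambda he^w\,dV$.

For the Laplacian, \eqref{mf} describes prescribed Gauss curvature and vortex equilibria \cite{CLMP}, and it is well understood. By \cite{BM,LS,Li,BT}, the solutions are bounded unless $\rho$ lies in a discrete set. Y.Y. Li \cite{Li} began the computation of the Leray--Schauder degree, and C.-C. Chen and C.-S. Lin completed it in \cite{CL1} and, with singular sources, in \cite{CL2}. Malchiodi \cite{Ma} gave a Morse theoretic proof in the regular case. Recent degree formulas concern the $N$-Laplacian \cite{ATW} and Toda systems \cite{HWZ}.

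Variable coefficients arise in axially symmetric problems in higher dimensions, and in combustion in a flow \cite{BKNR}. For $\div(a\nabla w)+\lambda ae^w=0$ in a planar domain, Ye and Zhou \cite{YZ} studied the concentration of solutions at critical points of $a$. Wei, Ye and Zhou found two phenomena that do not occur for the Laplacian. Any number of bubbles can accumulate at a strict local maximum of $a$ \cite{WYZ1} (see \cite{Zh} for a singular source there), and bubbles can approach the boundary \cite{WYZ2}. The method of Chen and Lin needs sharp estimates for isolated interior bubbles, so it does not apply. Morse theory does not apply either when $Y$ is not a gradient. To our knowledge the degree of \eqref{mf} has remained unknown for non-constant $a$, as has the existence of multiple bubbles at a general saddle point. We settle both problems.

The answer depends on the set of \emph{stagnation points}
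$$
\K=\K(Y)=\{Y=0\}\cup\{x\in\partial\Sigma: Y(x)\text{ is a positive multiple of the inward normal}\}.
$$
Assume that
\begin{itemize}
\item[(H)] the set $\C=a(\K\cup Q)$ is finite.
\end{itemize}
This holds for generic $Y$, since $\K$ is then finite, and for every $Y$ if $a$ is constant. For $c\in\C$ let $e(c)$ be the total Poincar\'e--Hopf index of $Y$ on $\K\cap\{a=c\}$ (Definition \ref{index}). Then $\sum_c e(c)=\chi(\Sigma)$. For $Y=\nabla\log a$, a nondegenerate interior extremum of $a$ counts $+1$ and a saddle counts $-1$. Put
$$
\Gamma=8\pi\Big\{\sum_{c\in\C}k_c\,c+\sum_{j\in J}(1+\alpha_j)a(q_j):\ k_c\in\N_0,\ J\subset\{1,\dots,n\}\Big\},
$$
where $\N_0=\N\cup\{0\}$, and expand
\begin{equation}\label{Z}
Z(X)=\prod_{c\in\C}(1-X^{c})^{e(c)}\prod_{j=1}^n\frac{1-X^{(1+\alpha_j)a(q_j)}}{1-X^{a(q_j)}}=\sum_{t\ge0}A_tX^t .
\end{equation}

\begin{theorem}\label{main}
Let $h$ be admissible, assume \textnormal{(H)}, and let $\rho\notin\Gamma$. Then the solutions of \eqref{mf} are uniformly bounded, and their Leray--Schauder degree is
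$$
d_\rho=\sum_{8\pi t<\rho}A_t .
$$
In particular, \eqref{mf} has a solution whenever this sum is not zero.
\end{theorem}

For $a=1$ and $Y=0$ we have $\K=\Sigma$ and $e(1)=\chi(\Sigma)$. This recovers the formulas of \cite{CL1,CL2}, which our proof does not use. For non-constant $a$ the degree is no longer determined by the topology of $\Sigma$ and the $\alpha_j$. It can vanish on an annulus, and on a disc it can be nonzero for arbitrarily large $\rho$; see Section \ref{last}.

The local form of the same computation gives clusters of bubbles. It does not need (H).

\begin{theorem}\label{cluster}
Let $p_1,\dots,p_l\notin Q\cup\partial\Sigma$ be distinct isolated zeros of $Y$, with indices $\iota_1,\dots,\iota_l$. Let $m_i\in\N$, and suppose that for each $i$ either $\iota_i<0$ or $m_i\le\iota_i$. Then for all small $\lambda>0$ there is a solution $w_\lambda$ of \eqref{gel}, and
$$
\lambda he^{w_\lambda}dV\rightharpoonup 8\pi\sum_{i=1}^l m_i\delta_{p_i}\qquad\text{as }\lambda\to0 .
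$$
In particular, for $\div(a\nabla w)+\lambda ae^w=0$, any number of bubbles can accumulate at each nondegenerate saddle point of $a$.
\end{theorem}

Both theorems rest on the following description of blow-up.

\begin{theorem}\label{compact}
Let $(Y_k,h_k)\to(Y,h)$ along a fixed line segment of pairs consisting of a smooth drift and an admissible weight. Let $w_k$ solve \eqref{gel} with data $(Y_k,h_k,\lambda_k)$, and assume $\sigma_k(\Sigma)\le\Lambda$. Then along a subsequence one of the following holds:
\begin{itemize}
\item[(a)] $w_k$ is bounded in $C(\Sigma)$;
\item[(b)] $\lambda_k\to0$ and $\sigma_k\rightharpoonup8\pi\sum_{p\in\S}m_p\delta_p$, where $\S\subset\K(Y)\cup Q$ is finite and nonempty, $m_p\in\N$ for $p\notin Q$, and $m_{q_j}\in\N\cup(1+\alpha_j+\N_0)$.
\end{itemize}
\end{theorem}

We never determine the profile of a cluster. After the drift is absorbed into a continuous potential, the theorem of Li and Shafrir counts the bubbles on suitable small discs, and we show that no mass remains between these discs. The degree then splits into a product of local degrees. The factor of a source of $Y$ is found by circle symmetry, and the factor of a saddle by cancelling it against a source. Circle symmetry was used in degree computations by Lin \cite{Lin}. A product formula reducing to a disc appears in \cite{HWZ} for Toda systems. For clusters caused by rough perturbations of the equation, see \cite{MMM}.

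\section{Preliminary}

We write $|x-y|$ for distance, $D_r$ for the disc $\{|z|<r\}\subset\R^2$, and $D=D_1$. Constants $C$ may depend on the mass bound $\Lambda$, and are uniform along a segment of data.

For $f\in L^p(\Sigma)$, $p>1$, let $w=Gf$ solve $Lw=f-\kappa/a$ with the side conditions of \eqref{mf}. The maximum principle and the Fredholm alternative show that $G:L^p\to C(\Sigma)$ is well defined, and it is compact. Put $S(w)=G(he^w)$. The solutions of \eqref{gel} are the fixed points of $\lambda S$ in $C(\Sigma)$. Those of \eqref{mf} are the fixed points of
$$
T_\rho(u)=\rho S(u)/I(u),\qquad I(u)=\int_\Sigma ahe^u\,dV .
$$
Let $T$ be a compact map and $O$ an open set. If the fixed points of $T$ in $\overline O$ form a bounded subset of $O$, we write $\deg(T,O)$ for the Leray--Schauder degree of $\mathrm{Id}-T$ on the intersection of $O$ with a large ball. Thus $d_\rho=\deg(T_\rho,C(\Sigma))$.

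Let $b(x)=\min\{1,\dist(x,\partial\Sigma)\}$, with $b=1$ if $\Sigma$ is closed. The kernel of $G$ satisfies the usual estimates for operators with smooth coefficients (see \cite{An} for the comparison with the Dirichlet Green function of the Laplacian):
\begin{gather}
-C\le G(x,y)\le C+C\log^+\frac{b(x)}{|x-y|},\qquad |\nabla_xG(x,y)|\le\frac{C}{|x-y|},\label{G1}\\
G(x,y)=-\frac1{2\pi}\log|x-y|+O(1)\quad\text{locally uniformly in the interior},\label{G2}\\
\partial_{n_x}G(x,y)\ge\frac{b(y)}{C|x-y|^2}\quad\text{for }x\in\partial\Sigma,\ n\text{ the inward normal}.\label{G3}
\end{gather}
By \eqref{G1}, a solution of \eqref{gel} with $\sigma(\Sigma)\le\Lambda$ satisfies $w\ge-C$, $\lambda\le C$ and $\|w\|_{W^{1,3/2}}\le C$.

\begin{lem}[cf. \cite{BM}]\label{small}
There is $\epsilon_0>0$ such that $\sigma(B_r(x))\le\epsilon_0$ implies $w\le C(r)$ on $B_{r/2}(x)$.
\end{lem}

\begin{proof}
The weight $h$ lies in $L^{p}$ for some $p>1$. Given $q<\infty$, \eqref{G1} and Jensen's inequality bound $e^w$ in $L^q(B_{3r/4}(x))$ if $\epsilon_0$ is small. For large $q$ this bounds $\lambda he^w$ in $L^{p'}(B_{3r/4}(x))$ for some $p'>1$. Now use \eqref{G1} again.
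\end{proof}

In an isothermal coordinate $z=x+iy$, equation \eqref{gel} reads
\begin{equation}\label{loc}
-\Delta w=Y\cdot\nabla w+\lambda He^w+f,\qquad \sigma=\lambda He^w\,dx\,dy,\qquad |f|\le C .
\end{equation}
Here $Y$ and $H$ are the drift and the weight multiplied by the conformal factor. We call them the \emph{coordinate forms}. Multiplying \eqref{loc} by $\xi\cdot\nabla w$, for a vector field $\xi$, gives the Pohozaev identity on a domain $\Omega$ with outward normal $\nu$:
\begin{multline}\label{poh}
\int_{\partial\Omega}\Big[(\xi\cdot\nabla w)\partial_\nu w-\tfrac12|\nabla w|^2\xi\cdot\nu+\lambda He^w\xi\cdot\nu\Big]\\
=\int_\Omega\Big[D\xi(\nabla w,\nabla w)-\tfrac12|\nabla w|^2\div\xi+\lambda e^w\div(H\xi)-(Y\cdot\nabla w+f)\,\xi\cdot\nabla w\Big].
\end{multline}

We quote two theorems.

\begin{theorem}\label{classical}
Let $-\Delta v_k=W_ke^{v_k}$ in $D$, with $\int_De^{v_k}\le C$, where the $W_k$ lie in a compact set of positive functions in $C(\overline D)$.
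\begin{itemize}
\item[(1)] \cite{Sh} $\sup_{D_{1/2}}v_k+C_1\inf_Dv_k\le C_2$ for some constants $C_1,C_2>0$.
\item[(2)] \cite{BM} If $\int_DW_ke^{v_k}\le2\pi$, then $\sup_{D_{1/2}}v_k\le C$.
\item[(3)] \cite{BM,LS} If no subsequence is locally bounded, then along a subsequence $W_ke^{v_k}$ converges in $D$ to a finite, possibly empty, sum of Dirac measures with masses in $8\pi\N$.
\end{itemize}
\end{theorem}

\begin{theorem}[\cite{IMV,IV}]\label{circle}
Let $S^1$ act continuously by linear isometries on a Banach space $E$, with fixed subspace $E_0$. Let $O$ be bounded, open and invariant, and let $T:\overline O\to E$ be compact and equivariant, without fixed points on $\partial O$. Then $\deg(T,O)=\deg(T|_{E_0},O\cap E_0)$.
\end{theorem}

It remains to define the index. Let $t=\dist(\cdot,\partial\Sigma)$. Take a cutoff $\varphi\geq0$ supported in $[0,1)$ with $\varphi(0)=1$, and a number $K>\max|Y|$. For small $\tau>0$ put
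\begin{equation}\label{collar}
Y_s=Y-sK\varphi(t/\tau)\nabla t,\qquad 0\le s\le1 ,
\end{equation}
with $Y_s=Y$ if $\Sigma$ is closed. At a point of $\K(Y_s)$, either $Y=0$, or $t\le\tau$ and $Y$ is a positive multiple of $\nabla t$. So for small $\tau$ all the sets $\K(Y_s)$ lie in any given neighbourhood of $\K(Y)$. The field $Y_1$ points outward along $\partial\Sigma$.

\begin{defi}\label{index}
A compact set $V\subset\Sigma$ is \emph{isolating} if its frontier in $\Sigma$ does not meet $\K\cup Q$. In that case $\ind(Y,V)$ is the total Poincar\'e--Hopf index of the zeros of $Y_1$ in $V$, for small $\tau$. Under (H), choose disjoint isolating sets $V_c$, $c\in\C$, with $V_c\cap(\K\cup Q)=(\K\cup Q)\cap\{a=c\}$, and put $e(c)=\ind(Y,V_c)$.
\end{defi}

By homotopy invariance the index does not depend on these choices. The set $\Sigma$ is always isolating, and $\ind(Y,\Sigma)=\chi(\Sigma)$. Suppose that at a point of $\K\cap\partial\Sigma$ we have $Y\ne0$ and the tangential part of $Y$ has a simple zero. Then this point contributes the sign of the derivative of the tangential part.

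\section{Mean field equations with drift}

We prove Theorem \ref{compact} in the first two subsections, and compute degrees in the last two.

\subsection{Bubbles near a concentration point}\label{sub1}

Let $w_k$ be as in Theorem \ref{compact}. Pass to a subsequence with $\sigma_k\rightharpoonup\sigma_\infty$, and let
$$
\S=\{x:\sigma_\infty(\{x\})\ge\epsilon_0\}.
$$
This set is finite. By Lemma \ref{small}, $w_k$ is locally bounded off $\S$, and hence locally bounded in $C^1$ off $\S\cup Q$. We pass to further subsequences freely and often omit the index $k$.

Fix $x_0\in\S$. Choose an isothermal chart with $x_0=0$ onto $\overline D$ (\emph{interior case}) or onto $\overline D\cap\{y\ge0\}$ (\emph{boundary case}). Take it so small that it contains no other point of $\S\cup Q$, and that $\sigma_\infty$ gives the punctured chart mass less than $1$. Write $H=|z|^{2\alpha}H_0$, where $\alpha=\alpha_j$ if $x_0=q_j$ and $\alpha=0$ otherwise. Put $\ell=\log^+(1/\lambda)$ and
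$$
\delta(z)=|z|,\quad \omega(z)=1+\big|\log|z|\big|\quad\text{(interior)};\qquad \delta(z)=y,\quad\omega(z)=1\quad\text{(boundary)}.
$$
For $|z|\le1/2$ with $\delta(z)>0$, let $B(z)$ be the disc with center $z$ and radius $\delta(z)/2$. We call $z$ \emph{heavy} if $\sigma(B(z))>2\pi$. By the choice of the chart, the heavy points tend to $0$ uniformly as $k\to\infty$.

\begin{lem}\label{whitney}
\begin{itemize}
\item[(1)] $\displaystyle\sup_{\frac12B(z)}w+\int_{\frac14B(z)}|\nabla w|^2\le C(1+\ell+|\log\delta(z)|)$.
\item[(2)] If $z$ is not heavy, then $\lambda He^w\le C\delta(z)^{-2}$ on $\frac12B(z)$, and $w(z)\le C\omega(z)$.
\item[(3)] Suppose that $z_k\to0$ and
\begin{equation}\label{vanish}
\lambda_k\,\delta(z_k)^2H(z_k)\,e^{A\omega(z_k)}\to0\qquad\text{for every }A>0 .
\end{equation}
Then $\sigma_k|_{B(z_k)}$, rescaled to $D$, subconverges to a finite, possibly empty, sum of Dirac measures with masses in $8\pi\N$.
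\end{itemize}
\end{lem}

\begin{proof}
Write $\delta=\delta(z)$. For $\zeta\in D$ set
$$
v(\zeta)=w(z+\delta\zeta/2)+\log\big(\lambda\delta^2H(z)/4\big),\qquad P(\zeta)=H(z+\delta\zeta/2)/H(z).
$$
Then
$$
-\Delta v=Pe^v+R,\qquad R=\tfrac\delta2\,Y\cdot\nabla v+\tfrac{\delta^2}4f,\qquad \int_DPe^v=\sigma(B(z)).
$$
The function $\log P$ is uniformly Lipschitz and vanishes at $0$. By \eqref{G1}, $\nabla v$ and $R$ are bounded in $L^{3/2}(D)$. Solve $-\Delta\psi=R$ with $\psi=0$ on $\partial D$. Then $\psi$ is bounded in $W^{2,3/2}\subset C^{0,2/3}(\overline D)$. So Theorem \ref{classical} applies to $v-\psi$, with $W=Pe^\psi$.

(1) Since $w\ge-C$, we have $\inf_Dv\ge\log(\lambda\delta^2H(z))-C\ge-C(1+\ell+|\log\delta|)$. Theorem \ref{classical}(1) gives the bound on $\sup w$. Let $\bar v$ be the mean of $v$ on $D$. Then $v-\bar v$ is bounded in $L^6(D)$, and $v-\bar v\le\sup_{\frac12B(z)}w+C$ on $D_{1/2}$. Testing the equation with $\chi^2(v-\bar v)$, where $\chi$ is a cutoff supported in $D_{1/2}$ and equal to $1$ on $D_{1/4}$, gives the bound on the energy.

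(2) The first bound is Theorem \ref{classical}(2). For the second, split $w(z)=\int G(z,\cdot)\,d\sigma$ into the integrals over $\frac12B(z)$ and over its complement. By the first bound and \eqref{G1}, each is at most $C+C\log^+(b(z)/\delta)\le C\omega(z)$.

(3) By \eqref{G1}, the mean of $w$ on $B(z)$ is at most $C\omega(z)$. So \eqref{vanish} gives $\bar v_k\to-\infty$. Since $\nabla v_k$ is bounded in $L^{3/2}$, no subsequence of $v_k$ is locally bounded. Apply Theorem \ref{classical}(3).
\end{proof}

We group the heavy points using the complete metric $|dz|/\delta(z)$ on the punctured plane or the half plane. Let $\mathcal B(z,R)$ denote its open balls.

\begin{lem}\label{groups}
There are $R>0$ and finitely many sequences of heavy points $z_k^1,\dots,z_k^N$, with mutual distances tending to infinity in this metric, such that every heavy point lies in some $\mathcal B(z^i_k,R)$. If $z_k^i$ satisfies \eqref{vanish}, then $\sigma_k(\mathcal B(z_k^i,R+1))$ converges to an element of $8\pi\N_0$.
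\end{lem}

\begin{proof}
A maximal family of heavy points with disjoint discs $B(z)$ has at most $\Lambda/2\pi$ members, and every heavy point is at bounded distance from one of them. Along a subsequence, the distance between any two members is bounded or tends to infinity. Keep one member from each class of members at bounded distance.

Condition \eqref{vanish} passes to points at bounded distance from $z_k^i$. Move $z_k^i$ to a fixed point by a similarity that preserves the metric. By Lemma \ref{whitney}(3), the transported measures converge on compact sets to a sum of atoms with masses in $8\pi\N$. Each atom is a limit of heavy points, so it lies in the closed ball of radius $R$.
\end{proof}

\subsection{The structure of the concentration set}\label{sub2}

Let $\Omega$ be the part of the chart with $|z|<1/2$, and let $E_k=\int_\Omega|\nabla w_k|^2$. In the boundary case let $J$ be the flat part of $\partial\Omega$.

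\begin{pro}\label{location}
If $x_0\notin Q$, then $x_0\in\K(Y)$. In the boundary case we also have $\int_J(\partial_yw_k)^2\le CE_k$ for large $k$.
\end{pro}

\begin{proof}
We have $E_k\to\infty$. Otherwise the Moser--Trudinger inequality would bound $e^{w_k}$ in $L^2(\Omega)$ along a subsequence, and $\sigma_\infty$ would have no atom at $0$. Since $\nabla w_k$ is bounded away from $0$,
$$
E_k^{-1}\,\nabla w_k\otimes\nabla w_k\,dx\,dy\rightharpoonup T\delta_0
$$
for a symmetric matrix $T$ of trace $1$.

Apply \eqref{poh} with an affine field $\xi=(\xi_1,\xi_2)$. The terms containing $\lambda$ or $f$ are bounded, and so is the integral over the circular part of $\partial\Omega$. On $J$ we have $\nabla w=(0,\partial_yw)$. Dividing by $E_k$ we obtain
$$
\lim_{k\to\infty}\frac1{2E_k}\int_J\xi_2\,(\partial_yw_k)^2=\xi(0)\cdot TY(0)+\tfrac12\div\xi-\operatorname{tr}(T\,D\xi),
$$
where the left side is $0$ in the interior case. The choices $\xi=(x,0)$ and $\xi=(y,0)$ give $T=\frac12\mathrm{Id}$. Then $\xi=(1,0)$ gives $Y_1(0)=0$, where $Y=(Y_1,Y_2)$ in the chart. Finally, $\xi=(0,1)$ gives $Y_2(0)=0$ in the interior case, and $Y_2(0)=\lim E_k^{-1}\int_J(\partial_yw_k)^2\ge0$ in the boundary case.
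\end{proof}

\begin{pro}\label{boundary}
In the boundary case, $\lambda_k\to0$ and $\sigma_\infty(\{x_0\})\in8\pi\N$.
\end{pro}

\begin{proof}
Heavy points exist for large $k$, because $w_k\le C$ at the other points by Lemma \ref{whitney}(2). Let $\delta_k$ be the infimum of $\delta$ over the heavy points. It is positive because $\sigma_k$ has bounded density near $x_0$ for each $k$, and $\delta_k\to0$. Lemma \ref{whitney}(1),(2) give $\sup_\Omega w_k\le C(1+\ell_k+|\log\delta_k|)$. Testing \eqref{loc} with $w_k$ on $\Omega$, we get
$$
E_k\le C+\Lambda\sup_\Omega w_k\le C(1+\ell_k+|\log\delta_k|).
$$
Take a heavy point $z$ with $\delta(z)\le2\delta_k$. By \eqref{G3}, $\partial_yw_k\ge1/(C\delta_k)$ on the interval of $J$ with length $\delta_k$ and center $\operatorname{Re}z$. Proposition \ref{location} therefore gives
$$
\delta_k^{-1}\le C(1+\ell_k+|\log\delta_k|).
$$
Hence $\ell_k\to\infty$, that is, $\lambda_k\to0$.

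Now every sequence $z_k^i$ of Lemma \ref{groups} satisfies \eqref{vanish}. Outside the balls $\mathcal B(z_k^i,R+1)$ we have $w_k\le C$, so the rest of $\Omega$ has mass $O(\lambda_k)$. The claim follows from Lemma \ref{groups}.
\end{proof}

\begin{pro}\label{interior}
In the interior case, $\lambda_k\to0$ and $\sigma_\infty(\{x_0\})=8\pi m$ with $m\in\N\cup(1+\alpha+\N_0)$. If the measures $\sigma_k$ are rotationally invariant in the chart, then $m=1+\alpha$.
\end{pro}

\begin{proof}
\textbf{Step 1:} Suppose that $r_k\to0$, $\sigma_k(D_{r_k})\to M$, and
\begin{equation}\label{neck}
r_k(1+\ell_k+|\log r_k|)\to0,\qquad \sigma_k(D_{Ar_k}\setminus D_{r_k/A})\to0\quad\text{for every }A>1 .
\end{equation}
We show that $M=0$ or $M=8\pi(1+\alpha)$.

Let $\hat w_k(\zeta)=w_k(r_k\zeta)$. The annuli in \eqref{neck} contain no heavy points for large $k$. By Lemma \ref{whitney}(2), the rescaled density of $\sigma_k$ is locally bounded on $\R^2\setminus\{0\}$. By \eqref{G1}, so is $\nabla\hat w_k$. The density thus has locally bounded logarithmic gradient and its integral tends to $0$, so it tends to $0$ locally uniformly. By elliptic estimates, $\nabla\hat w_k$ converges locally uniformly to the gradient of a harmonic function on $\R^2\setminus\{0\}$. The limit is bounded by $C/|\zeta|$, by \eqref{G1}. Its flux through the unit circle is $-M$, by \eqref{loc}. So it equals $-M\zeta/(2\pi|\zeta|^2)$.

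Apply \eqref{poh} on $D_{r_k}$ with $\xi=z$. There is no contribution from the origin, since for fixed $k$ the function $w_k$ is continuous and $\nabla w_k\in L^2$. The left side tends to $M^2/4\pi$. On the right the first two terms cancel. The third tends to $2(1+\alpha)M$, because $|z||\nabla\log H_0|\to0$ as $z\to0$. Summing Lemma \ref{whitney}(1) over dyadic annuli, we bound the last term by
$$
C\int_{D_{r_k}}|z|\,(1+|\nabla w_k|^2)\le Cr_k(1+\ell_k+|\log r_k|)\to0 .
$$
Thus $M^2=8\pi(1+\alpha)M$.

\textbf{Step 2:} We show that $\lambda_k\to0$. Otherwise $\lambda_k$ is bounded away from $0$ along a subsequence, and $\ell_k$ is bounded. If $r_k\to0$ slowly enough, then \eqref{neck} holds with $M=\sigma_\infty(\{x_0\})>0$. So $M=8\pi(1+\alpha)$. By \eqref{G1} and \eqref{G2},
$$
\liminf_{k\to\infty}w_k(z)\ge-4(1+\alpha)\log|z|-C\qquad\text{for }0<|z|<1/2 .
$$
Hence $\liminf\lambda_kHe^{w_k}\ge|z|^{-4-2\alpha}/C$, which is not integrable. This contradicts Fatou's lemma.

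\textbf{Step 3:} Now $\ell_k\to\infty$. Divide $\{\ell_k^{-3}\le|z|\le\ell_k^{-2}\}$ into concentric annuli whose number and moduli both tend to infinity. One of them has mass tending to $0$. Let $r_k$ be the geometric mean of its radii. Then \eqref{neck} holds, so $\sigma_k(D_{r_k})$ tends to $0$ or to $8\pi(1+\alpha)$.

For each sequence of Lemma \ref{groups}, the ratio $|z_k^i|/r_k$ tends to $0$ or to $\infty$, by \eqref{neck}. In the second case \eqref{vanish} holds, since $\lambda_k\ell_k^A\to0$ for every $A$. The corresponding ball then has limiting mass in $8\pi\N_0$. At the remaining points of $\Omega\setminus D_{r_k}$, Lemma \ref{whitney}(2) gives
$$
\lambda_kHe^{w_k}\le C\lambda_k|z|^{-C}\le C\lambda_k\ell_k^{3C}\to0 .
$$
Adding the contributions proves the claim on $m$. If $\sigma_k$ is rotationally invariant, the limit measures in the proof of Lemma \ref{groups} have no atoms. Then only $D_{r_k}$ contributes, and $m=1+\alpha$.
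\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
If $\S=\emptyset$, then (a) holds by Lemma \ref{small}. Otherwise $\lambda_k\to0$ by Propositions \ref{boundary} and \ref{interior}. Since $w_k$ is locally bounded off $\S$, the measure $\sigma_\infty$ is supported on $\S$. Propositions \ref{location}--\ref{interior} give (b).
\end{proof}

\noindent\textbf{Note.} Lemma \ref{small} uses only \eqref{G1}. At an interior point $x_0$, the remaining arguments use only \eqref{G1}, together with \eqref{G2} and \eqref{loc} near $x_0$. We will apply them to other kernels with these properties.

\subsection{Local degrees}

Let $V=(V_1,\dots,V_l)$ be disjoint isolating sets. Let $m=(m_1,\dots,m_l)$, where $m_i$ belongs to the discrete set
$$
M(V_i)=\Big\{k+\sum_{j\in J}(1+\alpha_j):\ k\in\N_0,\ J\subset\{j:q_j\in V_i\}\Big\}.
$$
Choose $\eta>0$ smaller than $\epsilon_0$, and smaller than half the distance from each $8\pi m_i$ to the rest of $8\pi M(V_i)$. With $\sigma=\lambda he^wdV$, define
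$$
O_\lambda(V,m)=\Big\{w\in C(\Sigma):\ |\sigma(V_i)-8\pi m_i|<\eta\text{ for all }i,\quad \sigma\big(\Sigma\setminus\textstyle\bigcup_iV_i\big)<\eta\Big\}.
$$

Consider the fixed points of $\lambda S$ in the closure of this set. By Theorem \ref{compact} they are bounded as long as $\lambda$ stays away from $0$. As $\lambda\to0$ they concentrate only in $\bigcup V_i$, since $\eta<\epsilon_0$. They do not concentrate on the frontiers, since the $V_i$ are isolating. By Theorem \ref{compact} and the choice of $\eta$, they satisfy
\begin{equation}\label{deep}
\sigma(V_i)\to8\pi m_i,\qquad\sigma\big(\Sigma\setminus\textstyle\bigcup_iV_i\big)\to0 .
\end{equation}
So for small $\lambda$ none of them lies on $\partial O_\lambda(V,m)$, and the number
$$
N(V,m)=\deg\big(\lambda S,O_\lambda(V,m)\big)
$$
is defined. By homotopy invariance and excision it does not depend on $\eta$ or on the small $\lambda$. The same argument shows that it is constant along any segment of data $(Y_s,h_s)$ for which the $V_i$ remain isolating.

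\begin{pro}\label{local}
$N(V,m)$ is the product over $i$ of the coefficients of $X^{m_i}$ in
$$
F_{V_i}(X)=(1-X)^{\ind(Y,V_i)}\prod_{q_j\in V_i}\frac{1-X^{1+\alpha_j}}{1-X}.
$$
\end{pro}

\begin{proof}
We use two models. In both, $\Sigma=\overline D$ is flat, the weight is $H=|z|^{2\alpha}$, and the isolating set is $\overline D_{1/2}$. In the \emph{source model}, $Y=\theta z$ with $\theta>0$, and $\alpha>-1$. In the \emph{saddle model}, $Y=(x,-y)$ and $\alpha=0$. The \emph{series} of a model is $\sum_mN(\overline D_{1/2},m)X^m$. A constant factor in $H$ can be absorbed into $\lambda$, so it does not change the series.

\textbf{Step 1:} The series of the source model is $1-X^{1+\alpha}$.

By Theorem \ref{circle} we may compute all degrees in the space of radial functions. For radial solutions the finite set $\S$ is contained in $\{0\}$, for any $\theta\ge0$. By Proposition \ref{interior}, $\sigma$ tends to $0$ or to $8\pi(1+\alpha)\delta_0$ as $\lambda\to0$. So the coefficient of $X^m$ vanishes unless $m\in\{0,1+\alpha\}$. Also, \eqref{deep} holds uniformly as $\theta$ decreases to $0$, and we may set $\theta=0$.

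By ODE uniqueness, the radial solutions for $\theta=0$ are
$$
w=2\log\frac{1+t}{1+t|z|^{2+2\alpha}},\qquad\lambda=\frac{8(1+\alpha)^2t}{(1+t)^2},\qquad\sigma(D)=\frac{8\pi(1+\alpha)t}{1+t},\qquad t>0 .
$$
They are bounded when $\lambda$ is bounded away from $0$, and there are none for large $\lambda$. So their total degree is $0$. For small $\lambda$ there are two. The one with $t<1$ has $m=0$, and it has index $1$ because $\lambda S$ is a contraction near it. The other has $m=1+\alpha$, and therefore has index $-1$.

\textbf{Step 2:} We prove a product formula on a general $\Sigma$. Let $U_p$, $p\in P$, be finitely many disjoint closed coordinate discs $\{|z|\le1\}$ in the interior. Suppose that on each of them the coordinate forms of $Y$ and $H$ are those of a model, up to a constant factor in $H$. Let $U_p'=\{|z|\le1/2\}\subset U_p$, and let $N_p(m)$ be the coefficients of the series of that model. We claim that
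\begin{equation}\label{product}
N\big((U_p')_{p\in P},(m_p)_{p\in P}\big)=\prod_{p\in P}N_p(m_p).
\end{equation}

Let $G_U$ be the Dirichlet Green operator of $L$ on $U=\bigcup U_p$, with $G_Uf$ extended by zero outside $U$. Put
$$
G_s=(1-s)G+sG_U,\qquad S_s(w)=G_s(he^w),\qquad0\le s\le1 .
$$
The kernels $G_s$ satisfy \eqref{G1} on $\Sigma$ and \eqref{G2} in the interior of $U$, uniformly in $s$. A fixed point of $\lambda S_s$ solves an equation of the form \eqref{loc} in the interior of $U$. Fixed points in the closure of $O_\lambda=O_\lambda((U'_p),(m_p))$ can concentrate only in $\bigcup U'_p$, since $\eta<\epsilon_0$. By the Note in Section \ref{sub2}, they are bounded for fixed $\lambda$ and satisfy \eqref{deep} uniformly in $s$. Hence
$$
\deg(\lambda S,O_\lambda)=\deg(\lambda S_1,O_\lambda)\qquad\text{for small }\lambda .
$$

The range of $S_1$ lies in $\bigoplus_pC_0(U_p)$, where $C_0(U_p)$ consists of the continuous functions that vanish outside the interior of $U_p$. By the reduction property, the degree can be computed in this subspace. There $\lambda S_1$ is the direct sum of the model maps. By \eqref{deep}, for small $\lambda$ it has the same fixed points in $O_\lambda$ as in the product of the corresponding model sets. Excision and the multiplicativity of the degree give \eqref{product}.

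Now suppose that $V_i\cap(\K\cup Q)$ is a finite set $P_i$ for each $i$, and that the points of $P_i$ are the centers of such discs $U_p\subset V_i$. By Theorem \ref{compact} and additivity, $N(V,m)$ is the sum of \eqref{product} over all $(m_p)$ with $\sum_{p\in P_i}m_p=m_i$ for every $i$. In other words:
\begin{itemize}
\item[($*$)] $N(V,m)$ is the product over $i$ of the coefficients of $X^{m_i}$ in the product of the model series of the points of $P_i$.
\end{itemize}

\textbf{Step 3:} The series $F$ of the saddle model is $(1-X)^{-1}$.

Choose a smooth even function $\phi$ with $\phi(y)=-y^2$ for $|y|\le1$, with $\phi(y)=(|y|-2)^2-5$ for $|y|\ge3/2$, and with $\phi'<0$ on $(0,2)$. On a large flat disc $\Sigma=\overline D_R$ take $h=1$ and $Y=\frac12\nabla(x^2+\phi(y))$. This field points outward on $\partial\Sigma$, and $\K=\{0,\pm2i\}$. On $\overline D$ it is the saddle model. On the discs of radius $1/2$ about $\pm2i$ it is a source model with $\alpha=0$, after rescaling. By ($*$) and Step 1,
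$$
\sum_mN(\Sigma,m)X^m=(1-X)^2F(X).
$$
The set $\Sigma$ is isolating for every drift. So the left side does not change when $Y$ is deformed to the field $z$, and then it equals $1-X$ by ($*$). Thus $F=(1-X)^{-1}$.

\textbf{Step 4:} In the general case, first deform $Y$ by \eqref{collar} to a field that points outward on $\partial\Sigma$. For small $\tau$ the $V_i$ remain isolating.

Next we change this field on a compact subset of the interior of $\bigcup V_i\setminus\partial\Sigma$. We make each $q_j\in\bigcup V_i$ a nondegenerate zero of index $1$, and make all other zeros in $\bigcup V_i$ nondegenerate. Both components of $GL_2(\R)$ are connected, and multiplication by a positive function does not change zeros. So we can also arrange that, on a small coordinate disc about each of these zeros, the coordinate form of the field is that of a source model (index $1$) or of the saddle model (index $-1$). These changes preserve $\ind(Y,V_i)$. The $V_i$ remain isolating along the segment from the old field to the new one, since nothing changes on their frontiers.

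Finally, join $h$ by a segment to an admissible weight that has the model form on these discs. Now ($*$) applies. A zero $p\notin Q$ of index $\iota_p$ contributes $(1-X)^{\iota_p}$, and $q_j$ contributes $1-X^{1+\alpha_j}$. The sum of the $\iota_p$ over $V_i\setminus Q$ is $\ind(Y,V_i)-\#(Q\cap V_i)$. So the product over $V_i$ is $F_{V_i}$.
\end{proof}

\subsection{The degree formula and existence of solutions}\label{last}

\begin{proof}[Proof of Theorem \ref{cluster}]
Let $V_i$ be disjoint closed discs about $p_i$ that contain no other point of $\K\cup Q$. By Proposition \ref{local},
$$
N(V,m)=\prod_{i=1}^l(-1)^{m_i}\binom{\iota_i}{m_i}\ne0 .
$$
So \eqref{gel} has a solution in $O_\lambda(V,m)$ for every small $\lambda$. Theorem \ref{compact} and \eqref{deep} identify the limit of $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $\lambda>0$ define the compact map
$$
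\Phi_\lambda(w)=\min\{\lambda,\ \rho/I(w)\}\,S(w).
$$
A fixed point of $\Phi_\lambda$ solves \eqref{gel} with some parameter $\mu\le\lambda$. It satisfies $\int a\,d\sigma\le\rho$, and equality holds if $\mu<\lambda$. In case (b) of Theorem \ref{compact} the parameter tends to $0$, and $\int a\,d\sigma_k$ tends to $8\pi\sum m_pa(p)\in\Gamma$. Since $\rho\notin\Gamma$, two things follow. The solutions of \eqref{mf} are bounded. Also, for each $\lambda_0>0$, the fixed points of $\Phi_\lambda$ are bounded uniformly in $\lambda\ge\lambda_0$.

On a fixed ball, $\Phi_\lambda=T_\rho$ for large $\lambda$. Therefore $d_\rho=\deg(\Phi_\lambda,C(\Sigma))$ for every $\lambda>0$.

Take $\lambda$ so small that $\lambda I(u)<\rho$ for all solutions $u$ of \eqref{mf}. A fixed point of $\Phi_\lambda$ with $\lambda I(w)\ge\rho$ would solve \eqref{mf}, so there is none. On the open set $O=\{w:\lambda I(w)<\rho\}$ we have $\Phi_\lambda=\lambda S$. Hence $d_\rho=\deg(\lambda S,O)$.

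Let $V=(V_c)_{c\in\C}$ be as in Definition \ref{index}. There are finitely many $m=(m_c)$ with $m_c\in M(V_c)$ and $8\pi\sum c\,m_c<\rho$. For small $\eta$ the corresponding sets $O_\lambda(V,m)$ are disjoint. Recall that $a=c$ on $V_c\cap(\K\cup Q)$ and that $\rho\notin\Gamma$. By Theorem \ref{compact}, for small $\lambda$ the fixed points of $\lambda S$ in $O$ are exactly those in these sets. So
$$
d_\rho=\sum_{8\pi\sum c\,m_c<\rho}N(V,m).
$$
By Proposition \ref{local}, this is the sum of the coefficients of the powers $X^t$ with $8\pi t<\rho$ in $\prod_cF_{V_c}(X^c)=Z(X)$.
\end{proof}

The theorem says nothing about existence when $d_\rho=0$ or $\rho\in\Gamma$. We give two situations in which $d_\rho\ne0$ for large $\rho$. Put $e(c)=0$ for $c\notin\C$.

\begin{cor}
Assume \textnormal{(H)} and $Q=\emptyset$. Suppose that $\sum_{k\ge1}e(kc)<0$ for some $c>0$. Then there is an unbounded open set of values $\rho$ for which \eqref{mf} is solvable for every admissible $h$.
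\end{cor}

\begin{proof}
If $d_\rho=0$ for all large $\rho\notin\Gamma$, then the series \eqref{Z} is a finite sum, and $s\mapsto Z(e^{-s})$ is entire. But the product in \eqref{Z} has a pole of order $-\sum_ke(kc)$ at $s=2\pi i/c$.
\end{proof}

For instance, let $Y=\nabla\log a$ on a disc or a sphere, with $\K$ finite and $\max a<2\min a$. The corollary applies if some level set of $a$ meets $\K$ in exactly one point, a nondegenerate interior saddle. For the Laplacian on these surfaces, $d_\rho=0$ for all large $\rho$.

\medskip
\noindent\textbf{Example.} Let $\Sigma\subset\{(r,t):r>0\}$ be a compact convex planar domain from whose interior $\gamma\ge1$ convex holes with disjoint closures have been removed. Assume that all boundary curves are smooth with nonvanishing curvature. For $N\ge3$ consider
\begin{equation}\label{Ndim}
-\Delta u=\rho\,\frac{e^u}{\int_\Omega e^u}\ \text{ in }\Omega=\{(x',t)\in\R^{N-1}\times\R:(|x'|,t)\in\Sigma\},\qquad u|_{\partial\Omega}=0 .
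\end{equation}
The rotationally symmetric solutions are the solutions of \eqref{mf} with $a=|\mathbb S^{N-2}|\,r^{N-2}$, $Y=\nabla\log a$ and $h=1$.

The drift has no zeros. The set $\K$ consists of the point of $\Sigma$ nearest to the axis, which has index $1$, and the point of each hole farthest from the axis, which has index $-1$. Let $c_0$ and $c_1,\dots,c_\gamma$ be the values of $a$ at these points. Then
$$
Z(X)=\frac{1-X^{c_0}}{\prod_{i=1}^\gamma(1-X^{c_i})},\qquad
d_\rho=\#\Big\{k\in\N_0^\gamma:\ \frac\rho{8\pi}-c_0<\sum_{i=1}^\gamma k_ic_i<\frac\rho{8\pi}\Big\}.
$$

\textbf{Case 1:} $\gamma=1$. Problem \eqref{Ndim} is solvable for every $\rho\notin\Gamma$ with $kc_1<\rho/8\pi<kc_1+c_0$ for some $k\in\N_0$. In the gaps between these intervals the degree vanishes, although $\Sigma$ is an annulus.

\textbf{Case 2:} $\gamma\ge2$ and $c_1/c_2$ is irrational. The gaps between consecutive numbers of the form $k_1c_1+k_2c_2$ tend to $0$. So in every dimension $N\ge3$, problem \eqref{Ndim} is solvable for all large $\rho$ outside the discrete set $\Gamma$.

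\end{document}
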